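\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BK}{\mathbb K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\tL}{\widetilde{\mathcal L}}
\newcommand{\sF}{\mathsf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
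\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Integral TQFT in equal characteristic]{Integral TQFT in equal characteristic for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the reduction modulo $p$ of the Witten--Reshetikhin--Turaev representations of mapping class groups at a $p$-th root of unity, for every simple Lie algebra and every prime $p$ at which the theory is nontrivial. The reduction is a Weil representation of the algebraic group $\Sp(2g)$, formed in the Verlinde category. We give a Verlinde-type formula for its formal character, and we describe its direct summands by tensor products of simple modules indexed by the exponents of the Lie algebra. The case of $\mathfrak{sl}_2$ is due to Gilmer and Masbaum.
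\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, $K$ an algebraic closure of $\BF_p$, and $\zeta$ a primitive $p$-th root of unity. We write $L_p(\nu)$ for the simple $\Sp(2g,K)$-module of highest weight $\nu$, and $\om_1,\dots,\om_g$ for the fundamental weights, with $\om_0=0$. Closed formulae for the character of $L_p(\nu)$ are known only for special families of weights, such as the fundamental ones \cite{Go,F}.

Gilmer and Masbaum found one such family in topology. The $\SO(3)$-TQFT at $\zeta$ can be defined over $\BZ[\zeta]$ \cite{GM1}. Modulo $1-\zeta$, its mapping class group representations have at most two composition factors \cite{GM2}. These are restrictions to $\Sp(2g,\BF_p)$ of $p-1$ explicit modules $L_p(\nu)$, whose dimensions are given by the Verlinde formula and a variant of it \cite{GM3}. In \cite[\S1]{GM3} they asked for further families, and proposed to look for them in the theories of other Lie algebras. The obstacle was that the necessary Integral TQFT existed only for $\SO(3)$.

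For a general simple Lie algebra, it is known that the invariants of closed $3$-manifolds are integral \cite{MW,Le} and that the representations preserve lattices \cite{CL}. The invariant of a closed manifold is also known modulo $1-\zeta$ \cite{Mu,Le}. But the description of the representations modulo $1-\zeta$ in \cite{GM2,GM3}, like the earlier work of Kerler \cite{Ke}, is confined to rank one. In this paper we determine these representations for all simple Lie algebras.

Let $\fg$ be simple of rank $\ell$, with Coxeter number $h$, positive roots $\Phi^+$, root lattice $Q$, Weyl group $W$ and highest short root $\al_0$. The colors of the theory at $\zeta$ are
\[
\Lambda_p=\{\la\in Q \text{ dominant}\mid \langle\la+\rho,\al_0^\vee\rangle<p\}.
\]
We assume throughout that $p\geq h+2$, since otherwise there is no nonzero color. We put
\[
d=(p-1)/2,\qquad N=\ell p-\dim\fg,\qquad [p]_t=t^{-d}+t^{1-d}+\dots+t^{d}.
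\]
The theory assigns a $\BQ(\zeta)$-vector space $V_p(g,\la)$ to a surface of genus $g\geq1$ with one framed point colored $\la$. The mapping class group $\Gamma_{g,1}$ acts projectively on it. For $\la=0$ this is the representation of the closed surface. The standard Dehn twist generators act by operators whose $p$-th power is the identity (see Section~\ref{sec3}). By a \emph{lift} of $\varphi\in\Gamma_{g,1}$ we mean the product of these operators along a word representing $\varphi$.

Let $R$ be the discrete valuation ring obtained from the Witt vectors of $K$ by adjoining $\zeta$ and $\pi=\sqrt{\zeta-1}$. It has uniformizer $\pi$ and residue field $K$. Let $\BK$ be its field of fractions. Finally, let $T_p$ be the set of homomorphisms $s:Q\to\mu_p\subset\BC^*$ with $s(\al)\neq1$ for all roots $\al$. We write $s_\al=s(\al)+s(\al)^{-1}$, and $\chi_\la$ for the Weyl character.

\begin{thm}\label{main}
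For all $g\geq1$ and $\la\in\Lambda_p$ there are an $R$-lattice $\cS_p(g,\la)$ in $V_p(g,\la)\otimes\BK$ and a rational $\Sp(2g,K)$-module $E_p(g,\la)$ with the following properties.

\emph{(i)} The lattice is preserved by the lifts of all mapping classes. There is an isomorphism
\[
\cS_p(g,\la)/\pi\,\cS_p(g,\la)\cong E_p(g,\la)
\]
under which any lift of $\varphi$ acts as the element of $\Sp(2g,\BF_p)$ induced by $\varphi$ on homology.

\emph{(ii)} The formal character of $E_p(g,\la)$ is
\begin{equation}\label{char}
\frac{1}{|W|\,p^{\ell}}\sum_{s\in T_p}\chi_\la(s)\prod_{\al\in\Phi^+}(2-s_\al)\ \prod_{i=1}^g\frac{[p]_{t_i}^{\,\ell}}{\prod_{\al\in\Phi^+}(t_i+t_i^{-1}-s_\al)} .
\end{equation}
\end{thm}

\begin{rem}
By the Brauer--Nesbitt theorem, the reduction of any other invariant lattice has the same composition factors over $K$. In particular, the Torelli group acts unipotently on it.
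\end{rem}

\begin{rem}
Evaluating (\ref{char}) at $\pm1\in\Sp(2g,K)$ shows that the two eigenspaces of the center have dimensions $\frac12(D\pm\delta)$, where
\[
D=\frac{p^{\ell(g-1)}}{|W|}\sum_{s\in T_p}\chi_\la(s)\prod_{\al\in\Phi^+}(2-s_\al)^{1-g},\qquad
\delta=\frac{1}{|W|p^{\ell}}\sum_{s\in T_p}\chi_\la(s)\prod_{\al\in\Phi^+}\frac{2-s_\al}{(2+s_\al)^{g}}.
\]
The first expression is the Verlinde formula. For $\fg=\mathfrak{sl}_2$ the second is, up to sign, the formula with cosines in \cite[Theorem~1.1]{GM3}. So these are two values of one character.
\end{rem}

Our second result says which modules arise. For $1\leq e<d$ put $n=d-e$, and define
\[
\cP_e=\Big\{\,\om_{g-\mu_1}+\dots+\om_{g-\mu_n}\ \Big|\ g\geq\mu_1\geq\dots\geq\mu_n\geq0,\ \ \mu_1+\mu_2\leq 2e+1\Big\},
\]
with $\mu_2=0$ if $n=1$. Let $\cE$ be the multiset obtained from the exponents of $\fg$ by deleting all copies of $d$, and deleting each exponent $e>d$ together with one copy of $p-1-e$. (Such a copy is always present.) If $p>2h$, nothing is deleted.

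\begin{thm}\label{summands}
As $\la$ runs over $\Lambda_p$, the indecomposable direct summands of the modules $E_p(g,\la)$ are exactly the indecomposable direct summands of the tensor products
\[
\bigotimes_{e\in\cE}L_p(\nu_e),\qquad \nu_e\in\cP_e .
\]
\end{thm}

\begin{rem}
The set $\cP_1$ is the family of Gilmer and Masbaum, so the $\SO(3)$-theory supplies the factor for the exponent $1$. The set $\cP_{d-1}$ is the family of fundamental weights studied by Gow \cite{Go}. For every $e$, the characters of the $L_p(\nu)$ with $\nu\in\cP_e$ can be computed by Howe duality. This method is due to Mathieu and Papadopoulo \cite{MP}, and to Foulle \cite{F} in the symplectic case; we claim no novelty for it.
\end{rem}

When $\cE$ has several elements, the summands in Theorem~\ref{summands} need not be simple. We do not obtain formulae for their individual composition factors, so this part of the question of \cite{GM3} remains open.

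\begin{question}
Which of the composition factors of $E_p(g,\la)$ have characters given by a Verlinde-type formula of their own?
\end{question}

Formula (\ref{char}) also has topological consequences. Andersen, Masbaum and Ueno \cite{AMU} conjectured that a pseudo-Anosov mapping class has infinite order in the quantum representations of all large levels, for some choice of boundary colors. For known cases see \cite{EJ,DK,De} and the references there. The next result is a homological criterion valid in every Lie type.

\begin{thm}\label{amu}
Fix $\fg$, and let $\varphi\in\Gamma_{g,1}$ have an eigenvalue of modulus greater than $1$ on homology. For all but finitely many primes $p$, there is a color $\la\in\Lambda_p$ such that $\varphi$ has infinite projective order on $V_p(g,\la)$.
\end{thm}

The modules $E_p(g,\la)$ are constructed as follows. Modulo $\pi$, the modular category of the TQFT becomes a symmetric fusion category $\cV$, the Verlinde category of $\fg$, with simple objects $X_\la$. In $\cV$ the symmetric algebra $\Sym\fg$ has finite length and is self-dual. Multiplications and contractions make $(\Sym\fg)^{\otimes g}$ into a Fock space, on which $\Sp(2g,K)$ acts by a Weil representation. We set
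\begin{equation}\label{defE}
E_p(g,\la)=\Hom_\cV\big(X_\la,(\Sym\fg)^{\otimes g}\big).
\end{equation}
To compare this with the TQFT, we take the Hopf algebra attached to a handle and divide its augmentation ideal by $\pi$. The main point is that the resulting lattice is self-dual and reduces to $\Sym\fg$.

This rescaling is modelled on the treatment of lollipops in \cite{GM1}, and is close in spirit to the core subalgebras of Habiro and Le \cite{HL}. Symmetric algebras, Koszul complexes and Weyl algebras in Verlinde categories were studied in \cite{EOV,E1,E2}, and Section~\ref{sec2} draws on ideas from those papers.

The paper is organized as follows. Section~\ref{sec2} contains two lemmas about symmetric algebras, the first of which is proved in Appendix~\ref{app}. In Section~\ref{sec3} we construct the lattice and compute the action of Dehn twists on its reduction. The theorems are proved in Section~\ref{sec4}. Section~\ref{sec5} contains an example and some comments.

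\section{Two lemmas}\label{sec2}

We first recall the category underlying the TQFT, in a form defined over $R$. Let $G$ be the adjoint group over $K$ of the type of $\fg$; we also write $\fg$ for its Lie algebra. Take Lusztig's form of the quantum group over $R$ at $v=\zeta^{(p+1)/2}$, and consider its tilting modules with weights in $Q$. We use the following standard facts \cite{AP,GeM}, \cite[II.E, II.H]{J}.

The indecomposable tilting modules $T(\la)$ reduce modulo $\pi$ to the indecomposable tilting modules of $G$. Their $\Hom$ spaces are free and commute with base change. If $\la\in\Lambda_p$, then $T(\la)$ is a Weyl module $X_\la$, which is simple over both $K$ and $\BK$. The other indecomposable tilting modules span a tensor ideal, and their characters vanish on $T_p$; this holds over $K$ and over $\BK$. The $\chi_\la$ with $\la\in\Lambda_p$ form an orthonormal basis of the $W$-invariant functions on $T_p$ for
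\begin{equation}\label{orth}
(f,f')=\frac1{|W|p^\ell}\sum_{s\in T_p}f(s)\overline{f'(s)}\prod_{\al\in\Phi^+}(2-s_\al),
\end{equation}
and $W$ acts freely on $T_p$.

Comparing characters on $T_p$, we see that for $\la\notin\Lambda_p$ the module $T(\la)\otimes\BK$ has no summand $X_\mu\otimes\BK$ with $\mu\in\Lambda_p$. Let $\cC$ be the quotient of the tilting category by the morphisms factoring through sums of such $T(\la)$. It follows that $\cC$ is an $R$-linear ribbon category in which every object is a sum of $X_\la$'s, and $\Hom(X_\la,X_\mu)=\delta_{\la\mu}R$.

An object of $\cC$ thus amounts to a family of free $R$-modules indexed by $\Lambda_p$. So we may speak of lattices in an object of $\cC_\BK=\cC\otimes\BK$. Tensor products of lattices are lattices, and the braiding $c$ respects them. We need three properties of $\cC$.

\begin{enumerate}
\item[(C1)] The category $\cC_\BK$ is modular, and is the scalar extension of the category over $\BQ(\zeta)$ that defines the TQFT. The twists $\theta_\la$ are $p$-th roots of unity \cite{Le}.
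\item[(C2)] The reduction $\cV=\cC\otimes K$ is a symmetric fusion category. The class of an object $Z$ of $\cV$ is determined by a function $[Z]$ on $T_p$, which is multiplicative in $Z$ and satisfies $[X_\la]=\chi_\la$.
\item[(C3)] We have $c_{Y,X}c_{X,Y}=\id+\pi^2\kappa_{X,Y}$, where $\kappa_{X,Y}$ is a morphism of $\cC$ that reduces to the action of a fixed nonzero multiple of the Casimir tensor of $\fg$.
\end{enumerate}
Property (C3) is read off from the product formula for the $R$-matrix. The terms involving $n$ positive root vectors are divisible by $\pi^{2n}$, and the first order term is the classical $r$-matrix.

Since $p\geq h+2$, the Killing form is nondegenerate and the highest root $\tilde\al$ lies in $\Lambda_p$. (The number $\langle\tilde\al+\rho,\al_0^\vee\rangle$ is $h+1$, except in type $G_2$, where it is $8$ and $p\geq11$.) Hence $\fg$ is the simple object $X_{\tilde\al}$ of $\cV$.

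In a symmetric category we write formulae with elements, as shorthand for identities between morphisms. Let $Y$ be an object with a nondegenerate symmetric form $\beta$. The tensor algebra of $Y$ is a Hopf algebra in which $Y$ is primitive. The form $\beta$ extends uniquely to a Hopf pairing, for which different degrees are orthogonal and
\begin{equation}\label{perm}
\om(u_1\cdots u_n,\,w_1\cdots w_n)=\sum_{\sigma\in S_n}\prod_i\beta(u_i,w_{\sigma(i)}).
\end{equation}
This pairing descends to the quotient $\Sym Y$. We say that $Y$ is \emph{finite of height $m$} if $\Sym Y$ has top degree $m$ and $\om$ is nondegenerate on $\Sym Y$.

Let $\Ver_p$ be the Verlinde category of $\SL_2$. Its simple objects $Y_1=\one,Y_2,\dots,Y_{p-1}$ are the images of the Weyl modules of dimensions $1,\dots,p-1$. Put $\xi=e^{2\pi\sqrt{-1}/p}\in\BC$, where $\pi$ has its usual meaning in the exponent.

\begin{lem}\label{sym}
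\emph{(i)} There is a symmetric tensor functor $\sF:\cV\to\Ver_p$ with $\sF(\fg)\cong\bigoplus_{e\in\cE}Y_{2e+1}$, and $1\leq e<d$ for all $e\in\cE$.

\emph{(ii)} For $1\leq e<d$, the object $Y_{2e+1}$ is finite of height $2(d-e)$, and
\[
\sum_n t^n\FP(\Sym^nY_{2e+1})=\prod_{k=e+1}^{d}(1-t\xi^k)(1-t\xi^{-k}).
\]

\emph{(iii)} The object $\fg$ of $\cV$ is finite of height $N$, and for $s\in T_p$
\[
\sum_n t^n\,[\Sym^n\fg](s)=\frac{(1-t^p)^\ell}{(1-t)^\ell\prod_{\al\in\Phi^+}(1-s_\al t+t^2)} .
\]
\end{lem}

The proof is given in Appendix~\ref{app}.

\begin{cor}\label{class}
In $\cV$, the objects $\Sym\fg$ and $\bigoplus_{\la\in\Lambda_p}X_\la^*\otimes X_\la$ have the same class.
\end{cor}

\begin{proof}
Setting $t=1$ in (iii) gives $p^\ell/\prod_{\al\in\Phi^+}(2-s_\al)$. By the second orthogonality relation for (\ref{orth}), this equals $\sum_\la|\chi_\la(s)|^2$.
\end{proof}

Now let $Y$ be finite of height $m$ in a symmetric fusion category over $K$, and put $S=\Sym Y$. For $u\in Y$, let $M_u$ be multiplication by $u$ on $S$, and let $D_u$ be its transpose with respect to $\om$. Then $[D_u,M_w]=\beta(u,w)$, and $\Delta D_u=(D_u\otimes 1)\Delta=(1\otimes D_u)\Delta$.

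Let $H=K^{2g}$ have symplectic basis $a_i,b_i$, with $\langle a_i,b_j\rangle=\delta_{ij}$. Define operators $\varrho_u(y)$ on $S^{\otimes g}$, linear in $y\in H$, by letting $\varrho_u(a_i)$ be $D_u$ and $\varrho_u(b_i)$ be $M_u$ on the $i$-th factor. An automorphism $U$ of $S^{\otimes g}$ \emph{implements} $\gamma\in\Sp(H)$ if
\begin{equation}\label{impl}
U\varrho_u(y)=\varrho_u(\gamma y)\,U\qquad(u\in Y,\ y\in H).
\end{equation}

Consider the operators
\[
P=\big(\id\otimes(\om\circ\Delta)\big)\circ\Delta\ \text{ on }S,\qquad
\Omega=(\id\otimes\om\otimes\id)\circ(\Delta\otimes\Delta)\ \text{ on }S\otimes S,
\]
and let $P'$ be the transpose of $P$. Both $P-\id$ and $\Omega-\id$ lower the degree, so all three are invertible. The functional $f=\om\circ\Delta$ satisfies
\[
f(uz)=\om(uz_{(1)},z_{(2)})+\om(z_{(1)},uz_{(2)})=2f(D_uz).
\]
This gives the first relation below. The second is its transpose, and the last two follow in the same way from the primitivity of $u$:
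\begin{equation}\label{rel}
\begin{aligned}
PM_u&=(M_u+2D_u)P, &\Omega\,(M_u\otimes1)&=(M_u\otimes 1+1\otimes D_u)\,\Omega,\\
P'D_u&=(D_u-2M_u)P',\qquad &\Omega\,(1\otimes M_u)&=(1\otimes M_u+D_u\otimes1)\,\Omega .
\end{aligned}
\end{equation}
Moreover $P$ and $\Omega$ commute with the contractions, and $P'$ commutes with the multiplications.

\begin{lem}\label{weil}
An automorphism implementing a given $\gamma$ is unique up to a scalar. There is a unique rational action of $\Sp(2g,K)$ on $S^{\otimes g}$ in which every $\gamma$ acts by an automorphism implementing it. The torus element $b_i\mapsto t_ib_i$, $a_i\mapsto t_i^{-1}a_i$ acts on $\bigotimes_i\Sym^{n_i}Y$ by $\prod_it_i^{\,n_i-m/2}$.
\end{lem}

We call this action the \emph{Weil representation}.

\begin{proof}
An endomorphism commuting with all multiplications is multiplication by some $z:\one\to S^{\otimes g}$. If it also commutes with all contractions, then these kill $z$. So $z$ is orthogonal to everything of positive degree, and is a scalar because $\om$ is nondegenerate. This proves the first claim.

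The implementable elements form a subgroup of $\Sp(H)$. It contains the torus, which is implemented by $\prod_it_i^{n_i}$. By (\ref{rel}), it contains nontrivial elements of the root subgroups for the roots $\pm2\epsilon_i$ and $-\epsilon_i-\epsilon_{i+1}$, where $\epsilon_i$ is the character $t_i$. Conjugating by the torus, we obtain these entire root subgroups. They generate $\Sp(H)$.

Hence for every $\gamma$ the linear system (\ref{impl}) has a one-dimensional space of solutions, spanned by an automorphism. These spaces form a line bundle over $\Sp(H)$. The pairs $(\gamma,U)$ therefore form a central extension of algebraic groups, with kernel $\mathbb G_m$ and quotient $\Sp(H)$. Since $\Sp(H)$ is semisimple and simply connected, the extension splits uniquely.

The torus acts by $\prod_it_i^{n_i}$ times a character. Each $n_i$ lies between $0$ and $m$ and takes both of these values. Invariance of the set of weights under the Weyl group forces the character to be $\prod_it_i^{-m/2}$.
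\end{proof}

By Lemmas~\ref{sym} and~\ref{weil}, formula (\ref{defE}) defines a rational $\Sp(2g,K)$-module.

\section{Results from TQFT}\label{sec3}

We use Lyubashenko's description of the quantum representations \cite{Ly}; see \cite{DGGPR} for its comparison with the TQFT. The coend
\[
\cL=\bigoplus_{\la\in\Lambda_p}X_\la^*\otimes X_\la
\]
is a Hopf algebra in $\cC$. We write $i_X:X^*\otimes X\to\cL$ for the structure maps, and $\mathrm m$ and $\eta$ for the product and unit. The counit, the coproduct and the Hopf pairing are given by
\begin{gather*}
\ep\, i_X=\ev_X,\qquad \Delta\, i_X=(i_X\otimes i_X)(\id\otimes\coev_X\otimes\id),\\
\om\,(i_X\otimes i_Y)=(\ev_X\otimes\ev_Y)(\id\otimes c_{Y^*,X}c_{X,Y^*}\otimes\id).
\end{gather*}
The Hopf pairing axioms include
\begin{equation}\label{hp}
\begin{aligned}
\om(\mathrm m\otimes\id)&=\om(\id\otimes\om\otimes\id)(\id\otimes\id\otimes\Delta),\\
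\om(\id\otimes\mathrm m)&=\om(\id\otimes\om\otimes\id)(\Delta\otimes\id\otimes\id).
\end{aligned}
\end{equation}
All these maps are defined over $R$. By modularity, $\om$ is nondegenerate over $\BK$.

View the surface as the boundary of a ball with $g$ handles attached in a row, the marked point lying on the ball. Then
\[
V_p(g,\la)\otimes\BK=\Hom(X_\la,\cL_\BK^{\otimes g}),
\]
where the two strands of the $i$-th factor enter the two feet of the $i$-th handle. Let $a_i$ be the meridian and $b_i$ the longitude of this handle. Let $c_i$ be the curve surrounding the second foot of handle $i$ and the first foot of handle $i+1$. The twists along these curves generate $\Gamma_{g,1}$ \cite[\S4.4]{FM}.

We identify $H$ with the homology of the surface over $K$. Orientations can be chosen so that $c_i$ has class $a_i-a_{i+1}$, and the twist along a curve of class $x$ acts on $H$ by
\begin{equation}\label{transv}
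y\longmapsto y-\langle x,y\rangle x .
\end{equation}
On $\cL_\BK^{\otimes g}$ the twists act as follows.

\smallskip
(a) The twist along $a_i$ acts on the $i$-th factor by the operator $A$ with $A\,i_X=i_X(\id\otimes\theta_X)$.

(b) The twist along $b_i$ is a linear combination of curve operators along $b_i$, with eigenvalues $\theta_\mu$. So it acts on the $i$-th factor by multiplication by the element $\mathrm v:\one\to\cL_\BK$ with $\om(\mathrm v\otimes\id)=\ep A$. By (\ref{hp}), this operator $B$ satisfies $\om(B\otimes\id)=\om(\id\otimes A)$. Thus $B$ is the transpose of $A$.

(c) The twist along $c_i$ acts on factors $i$ and $i+1$ by applying $\theta_{X\otimes Y^*}$ to the middle strands of $X^*\otimes X\otimes Y^*\otimes Y$. Since $\theta_{X\otimes Y^*}=c_{Y^*,X}c_{X,Y^*}(\theta_X\otimes\theta_{Y^*})$, this operator is
\[
C=(A\otimes A)\circ(\id\otimes\om\otimes\id)\circ(\Delta\otimes\Delta).
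\]

\smallskip
By (C1), the operators $A^p$, $B^p$ and $C^p$ are the identity.

We now define the lattice. Let $J=\ker\ep\subset\cL$, so that $\cL=\one\oplus J$. Let $J^n$ be the image of $J^{\otimes n}$ under multiplication, with $J^0=\one$. Put
\[
\tL=\sum_{n\geq0}\pi^{-n}J^n\ \subset\ \cL_\BK .
\]
This is an $R$-subalgebra containing $\cL$.

\begin{prop}\label{lattice}
The algebra $\tL$ is a lattice in $\cL_\BK$ and a sub-bialgebra, and $\om$ is a perfect $R$-valued pairing on it. There is an isomorphism of bialgebras $\tL/\pi\tL\cong\Sym\fg$ in $\cV$. It carries $\om$ to the pairing \emph{(\ref{perm})} associated with a nonzero multiple $\beta$ of the Killing form.
\end{prop}

\begin{proof}
\textbf{Step 1: integrality.} By (C3), we have $\om=\ep\otimes\ep+\pi^2\om_1$ with $\om_1$ defined over $R$. So $\om$ is divisible by $\pi^2$ on $J\otimes\cL$ and on $\cL\otimes J$. By (\ref{hp}) and induction, it is divisible by $\pi^{2a}$ on $J^a\otimes\cL$ and by $\pi^{2b}$ on $\cL\otimes J^b$. Since $2\max(a,b)\geq a+b$, it is $R$-valued on $\tL\otimes\tL$. In particular $\tL$ is contained in the dual lattice of $\cL$. So it is finitely generated, and is a lattice.

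On $J$ we have
\begin{equation}\label{prim}
\Delta=\id\otimes\eta+\eta\otimes\id+\Delta',\qquad\text{with }\Delta':J\to J\otimes J .
\end{equation}
Thus $\Delta$ maps $\pi^{-1}J$ into $\tL\otimes\tL$, which is a subalgebra of the braided tensor product. It follows that $\Delta(\tL)\subset\tL\otimes\tL$. Also $\ep$ is $R$-valued on $\tL$. Hence $S=\tL/\pi\tL$ is a bialgebra in $\cV$ with a Hopf pairing $\overline\om$.

\medskip\noindent
\textbf{Step 2: generators.} The action of $\fg$ on tilting $G$-modules gives dinatural maps $X^*\otimes X\to\fg^*\cong\fg$. These define a morphism $\partial:\cL/\pi\cL\to\fg$ in $\cV$, which vanishes on the unit. By (C3), the reduction of $\om_1$ is $\beta(\partial\otimes\partial)$, where $\beta$ is a nonzero multiple of the Killing form.

For $X=\fg$, the map $X^*\otimes X\to\fg$ is the bracket, up to sign. Composing the bracket with its adjoint gives the Casimir operator of $\fg$, which is a nonzero scalar. So $\partial$ is a split epimorphism on $J/\pi J$. Lift a section to a morphism $\sigma:X_{\tilde\al}\to J$ in $\cC$, and let $x:\fg\to S$ be the reduction of $\pi^{-1}\sigma$. Then
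\[
\overline\om(x\otimes x)=\beta .
\]
Moreover $x$ is primitive by (\ref{prim}), because $\pi^{-1}(J\otimes J)\subset\pi(\tL\otimes\tL)$.

\medskip\noindent
\textbf{Step 3: counting.} The map $x$ extends to a bialgebra morphism $\psi$ from the tensor algebra of $\fg$ to $S$. The pullback of $\overline\om$ along $\psi$ is a Hopf pairing extending $\beta$, so it is the pairing (\ref{perm}). The kernel of $\psi$ lies in the radical of this pairing. By Lemma~\ref{sym}(iii), the quotient of the tensor algebra by the radical is $\Sym\fg$. Therefore the image of $\psi$ surjects onto $\Sym\fg$.

On the other hand, $\tL$ and $\cL$ are lattices in the same object, so their reductions have the same class. By Corollary~\ref{class}, $S$ has the same class as $\Sym\fg$. Hence $\psi$ is surjective and its kernel is the whole radical. This gives the isomorphism $S\cong\Sym\fg$. It also shows that $\overline\om$ is nondegenerate, so that $\om$ is perfect on $\tL$.
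\end{proof}

From now on we identify $\tL/\pi\tL$ with $S=\Sym\fg$.

\begin{prop}\label{twists}
The twists along $a_i$, $b_i$ and $c_i$ preserve $\tL^{\otimes g}$. Modulo $\pi$, each acts as its transvection \emph{(\ref{transv})} does in the Weil representation on $S^{\otimes g}$.
\end{prop}

\begin{proof}
The twist acts trivially on the unit object, so $\theta_{X\otimes X^*}\coev_X=\coev_X$. For simple $X$ this says that the double braiding multiplies $\coev_X$ by $\theta_X^{-2}$. Hence $\om\Delta\,i_X=\theta_X^{-2}\ev_X$, that is,
\[
A^{-2}=\big(\id\otimes(\om\circ\Delta)\big)\circ\Delta .
\]
By Proposition~\ref{lattice}, the right-hand side preserves $\tL$ and reduces to $P$. Since $A^p=\id$, we have $A=(A^{-2})^d$. So $A$ preserves $\tL$ and reduces to $P^d$.

As $\om$ is perfect on $\tL$, the transpose $B$ also preserves $\tL$, and it reduces to $(P')^d$. By the formula in (c), the operator $C$ preserves $\tL\otimes\tL$ and reduces to $(P^d\otimes P^d)\,\Omega$. The inverses of $A$, $B$ and $C$ are powers of these operators, so they preserve the lattices too.

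Now $2d=-1$ in $K$. By (\ref{rel}), the three reductions implement the following maps, each of which fixes the remaining basis vectors:
\begin{align*}
A:&\quad b_i\mapsto b_i-a_i,\\
B:&\quad a_i\mapsto a_i+b_i,\\
C:&\quad b_i\mapsto b_i-(a_i-a_{i+1}),\qquad b_{i+1}\mapsto b_{i+1}+(a_i-a_{i+1}).
\end{align*}
These are the transvections (\ref{transv}) for $x=a_i$, $b_i$ and $a_i-a_{i+1}$.

By Lemma~\ref{weil}, each reduction agrees with the action of its transvection up to a scalar. Both operators have $p$-th power equal to the identity. So the scalar is a $p$-th root of unity in $K$, and therefore equals $1$.
\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{summands} and~\ref{amu}}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\cS_p(g,\la)=\Hom_\cC(X_\la,\tL^{\otimes g})$. By Proposition~\ref{lattice}, this is a lattice whose reduction is the space (\ref{defE}). Proposition~\ref{twists} proves (i) for the generators, and hence for all words in them.

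For (ii), note that $N/2=\ell d-|\Phi^+|$. So Lemma~\ref{sym}(iii) can be written as
\[
\sum_nt^{\,n-N/2}\,[\Sym^n\fg](s)=\frac{[p]_t^{\,\ell}}{\prod_{\al\in\Phi^+}(t+t^{-1}-s_\al)} .
\]
We have $S^{\otimes g}=\bigoplus_\la E_p(g,\la)\otimes X_\la$. The description of the torus action in Lemma~\ref{weil} therefore gives
\begin{equation}\label{gen}
\sum_{\la\in\Lambda_p}\chi_\la(s)\,\ch E_p(g,\la)=\prod_{i=1}^g\frac{[p]_{t_i}^{\,\ell}}{\prod_{\al\in\Phi^+}(t_i+t_i^{-1}-s_\al)} .
\end{equation}
The right-hand side is unchanged by $s\mapsto s^{-1}$. Pairing with $\chi_\la$ by means of (\ref{orth}) yields (\ref{char}).
\end{proof}

For Theorem~\ref{summands} we need the following consequence of Howe duality in characteristic $p$ \cite{AR,McN}; see also \cite{F}. For a partition $\mu=(\mu_1,\dots,\mu_n)$ with $\mu_1\leq g$, put $\nu(\mu)=\sum_j\om_{g-\mu_j}$, and let $T_n(\mu)$ be the indecomposable tilting $\Sp(2n,K)$-module of highest weight $\mu$. Then
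\begin{equation}\label{howe}
\sum_\mu \ch T_n(\mu)(y)\cdot\ch L_p(\nu(\mu))(t)=\prod_{i=1}^g\prod_{j=1}^n\big(t_i+t_i^{-1}+y_j+y_j^{-1}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{summands}]
Fix $e$ with $1\leq e<d$, and put $n=d-e$. Let $Z_e=(\Sym Y_{2e+1})^{\otimes g}$ with its Weil representation. The spaces $\Hom(Y_m,Z_e)$ are rational $\Sp(2g,K)$-modules.

\medskip\noindent
\textbf{Step 1: composition factors.} By Lemmas~\ref{sym}(ii) and~\ref{weil},
\begin{equation}\label{fp}
\sum_m\FP(Y_m)\,\ch\Hom(Y_m,Z_e)=\prod_{i=1}^g\prod_{k=e+1}^d\big(t_i+t_i^{-1}-\xi^k-\xi^{-k}\big).
\end{equation}
Let $q=-\xi^{d+1}$, the square root of $\xi$ with positive imaginary part, and put $y_j=q^{2j-1}$ in (\ref{howe}). Then $-y_j=\xi^{d+j}$, so the right-hand sides of (\ref{howe}) and (\ref{fp}) coincide.

The value $\ch T_n(\mu)(y)$ is now the quantum dimension of $T_n(\mu)$. Since $p>2n$, it is positive if $\mu$ lies in the open fundamental alcove, and zero otherwise \cite{AP,GeM}. The alcove condition is $\mu_1+\mu_2\leq p-2n=2e+1$. Simple characters are linearly independent, and all the coefficients involved are positive. So the composition factors of $\bigoplus_m\Hom(Y_m,Z_e)$ are exactly the $L_p(\nu)$ with $\nu\in\cP_e$.

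\medskip\noindent
\textbf{Step 2: semisimplicity.} We claim that distinct weights in $\cP_e$ are not linked. Let $x_j=\mu_j+n+1-j$. The coordinates of $\nu(\mu)+\rho$ form the complement of $\{x_1,\dots,x_n\}$ in $\{1,\dots,n+g\}$. So the linkage class of $\nu(\mu)$ determines the multiset of the classes $\pm x_j$ modulo $p$. It also determines the parity of $\sum x_j$, through the central character.

The alcove condition gives $x_1<p$ and $x_2<\min(x_1,p-x_1)$. So the multiset determines $x_2,\dots,x_n$, and it determines $x_1$ up to $x_1\mapsto p-x_1$. This last change alters the parity. The claim follows.

Simple modules for a reductive group have no self-extensions. By the linkage principle, we conclude that
\[
Z_e\cong\bigoplus_{\nu\in\cP_e}L_p(\nu)\otimes Z_{e,\nu},
\]
where the $Z_{e,\nu}$ are nonzero objects of $\Ver_p$ with trivial action.

\medskip\noindent
\textbf{Step 3: factorization.} The decomposition of $\sF(\fg)$ in Lemma~\ref{sym}(i) can be chosen orthogonal, since $\beta$ induces a nondegenerate symmetric form on each multiplicity space. By the uniqueness in Lemma~\ref{weil}, the Weil representation is compatible with $\sF$, and it takes orthogonal sums to tensor products. Hence
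\[
\bigoplus_{\la\in\Lambda_p}E_p(g,\la)\otimes\sF(X_\la)\ \cong\ \bigotimes_{e\in\cE}Z_e\ \cong\ \bigoplus_{(\nu_e)}\Big(\bigotimes_{e\in\cE}L_p(\nu_e)\Big)\otimes\Big(\bigotimes_{e\in\cE}Z_{e,\nu_e}\Big).
\]
The objects $\sF(X_\la)$ and $\bigotimes_eZ_{e,\nu_e}$ are all nonzero. Apply $\bigoplus_m\Hom(Y_m,-)$ and use the Krull--Schmidt theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amu}]
Put $k=g\sum_{\al\in\Phi^+}\hgt(\al)$, and let $p\geq h+2$ be a prime with $p-1>2k$. Suppose that $\varphi$ has finite projective order on $V_p(g,\la)$ for every $\la$. Embed $\overline\BQ$ in $\BC$ and in an algebraic closure of $\BK$. This identifies $K^*$ with the group of complex roots of unity of order prime to $p$. Let $\tau_1^{\pm1},\dots,\tau_g^{\pm1}$ correspond to the eigenvalues of $\varphi$ on $H$.

Let $U$ be a lift of $\varphi$ to $V_p(g,\la)$. Its determinant is a root of unity, so $U$ has finite order. Write each eigenvalue of $U$ as the product of a root of unity of $p$-power order and one of order prime to $p$. By Theorem~\ref{main}(i), the sum of the prime-to-$p$ parts is
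\[
r_\la=\ch E_p(g,\la)(\tau_1,\dots,\tau_g).
\]
Every automorphism of the prime-to-$p$ cyclotomic field extends to an automorphism of $\overline\BQ$ fixing all $p$-power roots of unity. Such an automorphism permutes the eigenvalues of $U$, because $U$ is defined over $\BQ(\zeta)$. Thus $r_\la\in\BQ$.

The multiset of the $\tau_i^{\pm1}$ is stable under $p$-th powers, and for $\tau\neq1$ we have
\[
[p]_\tau^2=\frac{2-\tau^p-\tau^{-p}}{2-\tau-\tau^{-1}} .
\]
So $\prod_i[p]_{\tau_i}=\pm p^a$, where $a$ is the number of indices with $\tau_i=1$.

For a primitive $p$-th root of unity $x$, the map $\al\mapsto x^{\hgt(\al)}$ lies in $T_p$. Evaluating (\ref{gen}) there, we find that the Laurent polynomial
\[
f(x)=\prod_{\al\in\Phi^+}\prod_{i=1}^g\big(\tau_i+\tau_i^{-1}-x^{\hgt(\al)}-x^{-\hgt(\al)}\big)
\]
takes values in $\BQ(\zeta)$ at all $p-1$ of these roots. The polynomial $x^kf(x)$ has degree $2k<p-1$. By interpolation its coefficients lie in $\BQ(\zeta)$. They also lie in the prime-to-$p$ cyclotomic field, so they are rational.

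Each $\tau_i$ is a root of $f$, and so has degree at most $2k$ over $\BQ$. Hence $\tau_i^M=1$ for an integer $M$ depending only on $k$. The characteristic polynomial of $\varphi^M$ on integral homology is therefore congruent to $(x-1)^{2g}$ modulo $p$. By hypothesis it is not equal to $(x-1)^{2g}$, so only finitely many $p$ are possible.
\end{proof}

\section{Further comments}\label{sec5}

We work out the case $\fg=\mathfrak{sl}_3$, $p=7$. Here $\cE=\{1,2\}$ and $N=6$. In Dynkin labels the colors are $00$, $11$, $22$, $30$ and $03$. By Lemma~\ref{sym}(iii), we have $\Sym^{6-n}\fg\cong\Sym^n\fg$ in $\cV$, and the degrees $n=0,1,2,3$ are
\[
X_{00},\qquad X_{11},\qquad X_{00}\oplus X_{11}\oplus X_{22},\qquad X_{00}\oplus X_{11}\oplus X_{30}\oplus X_{03}.
\]
In genus one, $E_7(1,0)$ has character $t^3+t+1+t^{-1}+t^{-3}$. Its composition factors have dimensions $4$ and $1$, matching the splitting of $V_7(1,0)$ under charge conjugation.

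In genus two, $E_7(2,0)$ has dimension $56$. Its character is the sum of the Weyl characters of highest weights $3\om_2$, $\om_2$, $0$ and $3\om_1$. So its composition factors are $L_7(3\om_2)$ of dimension $25$, two copies of $L_7(\om_2)$ of dimension $5$, the trivial module, and $L_7(3\om_1)$ of dimension $20$. The bound of two composition factors in \cite{GM2} is thus special to rank one.

A second check comes from closed $3$-manifolds. The maps $\eta$ and $\ep$ are the operators for attaching a $1$-handle and a $2$-handle, and both are defined on $\tL$. Let $M$ have a Heegaard splitting with gluing map $\varphi$, where the identity gives $S^3$. Up to a root of unity, the normalized invariant of $M$ is $\ep^{\otimes g}U\eta^{\otimes g}$, with $U$ a lift of $\varphi$.

Modulo $\pi$ this is an extremal matrix coefficient of the Weil representation. By Lemma~\ref{weil}, it is the $(N/2)$-th power of the determinant of the block of $\varphi_*$ on the span of the $a_i$. For a rational homology sphere we get $\pm|H_1(M;\BZ)|^{N/2}$. This agrees with the congruences of Murakami \cite{Mu} and Le \cite{Le}.

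Finally, suppose that $\fg$ is simply laced. The theory of the simply connected group at level $p-h$ is the product of the theory considered here with an abelian one \cite{MW,Le}. So Theorem~\ref{amu} also applies to the $\SU(n)$ representations at the levels $k$ for which $k+n$ is prime. The theorem does not control the color $\la$, and so gives no conclusion for closed surfaces.

\appendix
\section{Proof of Lemma~\ref{sym}}\label{app}

\noindent\textbf{Step 1: the functor $\sF$.} Since $p>h$, restriction to a principal $\SL_2$ induces a symmetric tensor functor $\sF:\cV\to\Ver_p$ \cite{O,CEO}. It is exact and faithful, and it commutes with symmetric and exterior powers.

The restriction of $\fg$ is a tilting module \cite{Se}. Its character is the sum of the Weyl characters of dimension $2e+1$, where $e$ runs over the exponents. We have $1\leq e\leq h-1\leq p-3$. In the Grothendieck group of $\Ver_p$, such a Weyl character becomes
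\[
Y_{2e+1}\ \text{ if }e<d,\qquad 0\ \text{ if }e=d,\qquad -Y_{2(p-1-e)+1}\ \text{ if }e>d .
\]
The sum is the class of an object, so the negative terms cancel against positive ones. This proves (i). In particular, $\sF(\fg)$ has no summand $\one$.

The deleted exponents contribute zero to the sum of the numbers $p-2e-1$. Therefore
\begin{equation}\label{height}
\sum_{e\in\cE}(p-2e-1)=\ell p-\dim\fg=N .
\end{equation}

\medskip\noindent
\textbf{Step 2: the objects $Y_m$.} Let $m=2e+1$ with $3\leq m\leq p-2$. For $n<p$, the $n$-th symmetric and exterior powers of $Y_m$ are cut out by idempotents. They are thus images of tilting $\SL_2$-modules with even weights, and their Frobenius--Perron dimensions are the Gaussian binomials $\genfrac[]{0pt}{}{n+m-1}{n}$ and $\genfrac[]{0pt}{}{m}{n}$ at $q=-\xi^{d+1}$. As in \cite{EOV}, it follows that
\[
\Sym^{p-m}Y_m\cong\one\cong{\textstyle\bigwedge^m}Y_m,\qquad \Sym^{p-m+1}Y_m=0={\textstyle\bigwedge^{m+1}}Y_m .
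\]
So $\Sym Y_m$ has top degree $p-m=2(d-e)$. In degrees less than $p$ the pairing (\ref{perm}) is nondegenerate on symmetric powers, because $n!$ is invertible. Hence $Y_m$ is finite of this height.

Following \cite{E1}, consider the Koszul complex $\bigwedge Y_m\otimes\Sym Y_m$. In total degree $n$ it has the usual homotopy from $n\cdot\id$ to zero, so it is exact for $0<n<p$. It vanishes for $n>p$. For $n=p$ its only term is $\bigwedge^mY_m\otimes\Sym^{p-m}Y_m\cong\one$, in odd homological degree. Its homology thus consists of two copies of $\one$, and its graded Euler characteristic is $1-t^p$. Since
\[
\sum_a(-t)^a\FP\big({\textstyle\bigwedge^a}Y_m\big)=\prod_{|k|\leq e}(1-t\xi^k),
\]
we obtain (ii).

Symmetric algebras, their pairings and Koszul complexes are all multiplicative in orthogonal sums. Applying $\sF$ and using (\ref{height}), we see that $\fg$ is finite of height $N$. We also see that $\sF$ takes $\Sym^N\fg$ to $\one$, and takes the Koszul homology of $\fg$ to a sum of copies of $\one$.

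\medskip\noindent
\textbf{Step 3: $\sF$ detects trivial objects.} Suppose that $\sF(X_\la)$ is a sum of copies of $\one$. We claim that $\la=0$.

As $\sF(\fg)$ has no trivial summand and $\sF$ is faithful, the action $\fg\otimes X_\la\to X_\la$ is zero in $\cV$. By (C3), the double braiding on $X_\la\otimes X_\mu$ is then congruent to the identity modulo $\pi^3$, for every $\mu$. On the isotypic component of $X_\nu$ it is the scalar $\theta_\nu\theta_\la^{-1}\theta_\mu^{-1}$, which is a $p$-th root of unity. A nontrivial $p$-th root of unity differs from $1$ by a unit times $\pi^2$. So the double braiding is the identity, and $\la=0$ by modularity.

\medskip\noindent
\textbf{Step 4: the character.} Fix $s\in T_p$, and put $\Theta(t)=\sum_nt^n[\Sym^n\fg](s)$. By Steps 2 and 3, we have $\Sym^N\fg\cong\one$, so $\Theta$ has degree exactly $N$. By the same steps, the Koszul homology of $\fg$ is a sum of copies of $\one$. Taking Euler characteristics gives
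\[
\Theta(t)\cdot\sum_a(-t)^a\big[{\textstyle\bigwedge^a}\fg\big](s)=(1-t^p)^{|\cE|}.
\]
Both factors are polynomials, and $\Theta(0)=1$. Hence $\Theta(t)=\prod_{j\in\BZ/p}(1-t\xi^j)^{a_j}$ for some integers $a_j\geq0$.

Let $n_j$ be the multiplicity of $\xi^j$ as an eigenvalue of $s$ on the complex Lie algebra. For $n<p$, the object $\Sym^n\fg$ is the image in $\cV$ of the ordinary symmetric power, which is a direct summand of the tilting module $\fg^{\otimes n}$. Therefore
\[
\prod_{j\in\BZ/p}(1-t\xi^j)^{a_j+n_j}\equiv1\pmod{t^p}.
\]
Taking logarithms, we get $\sum_j(a_j+n_j)\xi^{jn}=0$ for $1\leq n<p$. So $a_j+n_j$ does not depend on $j$. The sum of these $p$ numbers is $N+\dim\fg=\ell p$, so each equals $\ell$. Thus
\[
\Theta(t)=\frac{(1-t^p)^\ell}{\prod_j(1-t\xi^j)^{n_j}},
\]
which is the formula in (iii). \qed

\begin{thebibliography}{DGGPR}

\bibitem[AR]{AR} A. M. Adamovich and G. L. Rybnikov, Tilting modules for classical groups and Howe duality in positive characteristic, Transform. Groups 1 (1996).

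\bibitem[AP]{AP} H. H. Andersen and J. Paradowski, Fusion categories arising from semisimple Lie algebras, Comm. Math. Phys. 169 (1995).

\bibitem[AMU]{AMU} J. E. Andersen, G. Masbaum and K. Ueno, Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$, Math. Proc. Cambridge Philos. Soc. 141 (2006).

\bibitem[CL]{CL} Q. Chen and T. Le, Almost integral TQFTs from simple Lie algebras, Algebr. Geom. Topol. 5 (2005).

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof and V. Ostrik, Asymptotic properties of tensor powers in symmetric tensor categories, Pure Appl. Math. Q. 20 (2024).

\bibitem[DGGPR]{DGGPR} M. De Renzi, A. Gainutdinov, N. Geer, B. Patureau-Mirand and I. Runkel, Mapping class group representations from non-semisimple TQFTs, arXiv:2010.14852.

\bibitem[De]{De} R. Detcherry, The Andersen--Masbaum--Ueno conjecture for the derived subgroup of the Johnson kernel, arXiv:2603.29397.

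\bibitem[DK]{DK} R. Detcherry and E. Kalfagianni, Quantum representations and monodromies of fibered links, Adv. Math. 351 (2019).

\bibitem[EJ]{EJ} J. K. Egsgaard and S. F. J{\o}rgensen, The homological content of the Jones representations at $q=-1$, arXiv:1402.6059.

\bibitem[E1]{E1} P. Etingof, Koszul duality and the PBW theorem in symmetric tensor categories in positive characteristic, Adv. Math. 327 (2018).

\bibitem[E2]{E2} P. Etingof, Clifford and Weyl algebras in symmetric tensor categories, arXiv:2607.16910.

\bibitem[EOV]{EOV} P. Etingof, V. Ostrik and S. Venkatesh, Computations in symmetric fusion categories in characteristic $p$, Int. Math. Res. Not. (2017).

\bibitem[FM]{FM} B. Farb and D. Margalit, A primer on mapping class groups, Princeton University Press, 2012.

\bibitem[F]{F} S. Foulle, Characters of the irreducible representations with fundamental highest weight for the symplectic group in characteristic $p$, arXiv:math/0512312; and Ph.D. thesis, Lyon, 2004.

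\bibitem[GeM]{GeM} G. Georgiev and O. Mathieu, Fusion rings for modular representations of Chevalley groups, Contemp. Math. 175 (1994).

\bibitem[GM1]{GM1} P. M. Gilmer and G. Masbaum, Integral lattices in TQFT, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[GM2]{GM2} P. M. Gilmer and G. Masbaum, Irreducible factors of modular representations of mapping class groups arising in Integral TQFT, Quantum Topol. 5 (2014).

\bibitem[GM3]{GM3} P. M. Gilmer and G. Masbaum, An application of TQFT to modular representation theory, Invent. Math. 210 (2017); arXiv:1606.09532.

\bibitem[Go]{Go} R. Gow, Construction of $p-1$ irreducible modules with fundamental highest weight for the symplectic group in characteristic $p$, J. London Math. Soc. 58 (1998).

\bibitem[HL]{HL} K. Habiro and T. Le, Unified quantum invariants for integral homology spheres associated with simple Lie algebras, Geom. Topol. 20 (2016).

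\bibitem[J]{J} J. C. Jantzen, Representations of algebraic groups, second edition, Amer. Math. Soc., 2003.

\bibitem[Ke]{Ke} T. Kerler, $p$-Modular TQFT's, Milnor torsion and the Casson--Lescop invariant, arXiv:math/0203256.

\bibitem[Le]{Le} T. Le, Quantum invariants of 3-manifolds: integrality, splitting, and perturbative expansion, Topology Appl. 127 (2003).

\bibitem[Ly]{Ly} V. Lyubashenko, Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity, Comm. Math. Phys. 172 (1995).

\bibitem[MW]{MW} G. Masbaum and H. Wenzl, Integral modular categories and integrality of quantum invariants at roots of unity of prime order, J. Reine Angew. Math. 505 (1998).

\bibitem[MP]{MP} O. Mathieu and G. Papadopoulo, A character formula for a family of simple modular representations of $GL_n$, Comment. Math. Helv. 74 (1999).

\bibitem[McN]{McN} G. McNinch, Filtrations and positive characteristic Howe duality, Math. Z. 235 (2000).

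\bibitem[Mu]{Mu} H. Murakami, Quantum $SO(3)$-invariants dominate the $SU(2)$-invariant of Casson and Walker, Math. Proc. Cambridge Philos. Soc. 117 (1995).

\bibitem[O]{O} V. Ostrik, On symmetric fusion categories in positive characteristic, Selecta Math. 26 (2020).

\bibitem[Se]{Se} G. Seitz, Unipotent elements, tilting modules, and saturation, Invent. Math. 141 (2000).

\end{thebibliography}

\end{document}
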